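# The number of isogeny classes of abelian varieties over a fixed finite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula for the number of isogeny classes of $g$-dimensional abelian varieties over $\mathbf F_q$ as $g\to\infty$, with a power-saving error that is uniform in $q$. For fixed $q$, this number was previously known only up to a factor $g^{O(g)}$. We deduce Lee's conjecture that almost all isogeny classes are simple, with the exact rate of convergence. We also find the limiting distributions of the $p$-rank, the Frobenius traces and the Galois group. The method gives an asymptotic formula for the number of algebraic integers of large degree with all conjugates in a fixed interval of length greater than 4.

## 1. Introduction

Let $q=p^\nu$, and let $N_q(g)$ be the number of isogeny classes of $g$-dimensional abelian varieties over $\mathbf F_q$. Let $N_q^{\rm s}(g)$ count the simple ones. Put
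$$v_g=\frac{2^g}{g!}\prod_{j=1}^g\Big(\frac{2j}{2j-1}\Big)^{g+1-j}=g^{-g/2+o(g)}.$$

### Previous results

- DiPippo and Howe [DH, Theorem 1.1] proved that $N_q(g)\sim(1-1/p)\,v_g\,q^{g(g+1)/4}$ for **fixed $g$** and $q\to\infty$. Their error term is useful only when $q$ exceeds roughly $6^{2g^2}$.
- For **fixed $q$**, the lower bound of [DH, Theorem 1.3] and the upper bound of Lipnowski and Tsimerman [LT, §2] give
$$g^{-g+o(g)}\le N_q(g)\,q^{-g(g+1)/4}\le g^{g+o(g)}.$$
- Lee [Le] proved that $\limsup_{g}N^{\rm s}_q(g)/N_q(g)=1$. He conjectured that the limit is 1 [Le, Conjecture 1.4].
- Robinson [Ro] showed that an interval of length greater than 4 contains infinitely many complete sets of conjugate algebraic integers. Following Smith [Sm], Orloski and Sardari [OS] counted those of degree $g$ with a prescribed distribution, up to a factor $\exp(O(g^{2-\delta}))$.

To my knowledge, the order of magnitude of $N_q(g)$ was not known for any fixed $q$.

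### Two constants

Let $\eta_k=1$ for even $k$ and $\eta_k=0$ for odd $k$, and put
$$\gamma_k(t)=(4\pi k)^{-1/2}e^{-(t+\eta_k)^2/4k}.$$
Define $S_k\in\mathbf Z[a_1,\dots,a_k]$ by $1+\sum a_kz^k=\exp(-\sum S_kz^k/k)$. Set
$$w_n(a_1,\dots,a_n)=\prod_{k=1}^n kq^{-k/2}\gamma_k(q^{-k/2}S_k),\qquad \Theta_q=\lim_{n\to\infty}\sum_{a\in\mathbf Z^n}w_n(a).$$

For a monic polynomial $H$ of degree $d$, write $F_H(x)=x^dH(x+q/x)$. Call a monic $H\in\mathbf Z_p[y]$ *admissible* if $\nu$ divides $e\cdot\operatorname{ord}_p\phi(0)$ whenever $\phi$ is a monic $\mathbf Q_p$-irreducible factor of $F_H$ of exact multiplicity $e$. Using the Haar probability measure on the coefficient space $\mathbf Z_p^d$, put
$$\kappa_{q,d}=(1-1/p)\operatorname{meas}\{H\text{ admissible},\ H\equiv y^d \bmod p\},\qquad \kappa_q=\sum_{d\ge0}\kappa_{q,d}.$$
In particular $\kappa_{q,0}=1-1/p$.

### New results

Throughout, $O(\varepsilon)$ means $O((\log g)^C/g)$ for some absolute constant $C$, and $g$ is sufficiently large.

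**Theorem A.** Uniformly in $q$,
$$N_q(g)=(1+O(\varepsilon))\,\Theta_q\,\kappa_q\,v_g\,q^{g(g+1)/4}.$$
Here $\kappa_q=1$ if $q$ is prime, and in general
$$0\le\kappa_q-(1-1/p)\le q^{-1/2},\qquad |\Theta_q-1-2e^{-4\pi^2q}|\le7e^{-5\pi^2q}.$$

Together with [DH], this gives $N_q(g)\sim\Theta_q\kappa_qv_gq^{g(g+1)/4}$ as $q^g\to\infty$ in any manner. Since $\Theta_q>1$, the prediction from volume and $p$-adic density alone is false for every fixed $q$, although only slightly: $\Theta_2-1\approx10^{-34}$.

**Theorem B.** Fix $q$. Choose an isogeny class of dimension $g$ uniformly at random, with Frobenius polynomial $F=x^{2g}+a_1x^{2g-1}+\cdots$. As $g\to\infty$:

1. Lee's conjecture holds. More precisely,
$$1-\frac{N_q^{\rm s}(g)}{N_q(g)}\sim\frac{N_q(1)}{2\sqrt\pi}\,\sqrt g\;q^{-g/2}.$$
2. With probability $1-O(\varepsilon)$, the Galois group of $F$ is $W_g=(\mathbf Z/2)\wr\mathfrak S_g$, the class is absolutely simple, and it contains a principally polarized variety.
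3. The probability that the $p$-rank is $g-d$ tends to $\kappa_{q,d}/\kappa_q$. For $q=p$ this is $(1-1/p)p^{-d}$.
4. The probability that $(a_1,\dots,a_n)$ takes a given value tends to
$$\Theta_q^{-1}\lim_{m\to\infty}\sum_{a_{n+1},\dots,a_m\in\mathbf Z}w_m(a_1,\dots,a_m).$$

**Theorem C.** Let $I$ be a closed interval of length $4\rho>4$. The number of monic integer polynomials of degree $g$ with all roots in $I$ is
$$(1+O(\varepsilon))\,\Theta(I,g)\,v_g\,\rho^{g(g+1)/2}.$$
Here $\Theta(I,g)\asymp1$ is the explicit Gaussian sum defined in §5. All but a proportion $O(\varepsilon)$ of these polynomials are irreducible. The implied constants depend only on $\rho$.

### Method

We start from the idea of Calegari and Huang [CH]. They count algebraic integers by the volume of a region in coefficient space, treat that volume as a Selberg-type distribution on the roots, and analyse it in large degree with Fam's recursion. Their passage from volume to lattice points needs fixed degree, as they point out in [CH, §1.3]. We make this passage when the degree grows and the region containing the roots is fixed.

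There are two difficulties. First, the leading coefficients typically have bounded size, so their discreteness never disappears. We therefore compute the volume of individual slices of the region (§3), which produces $\Theta_q$. Second, the region has thin parts, where volume need not control lattice points. We separate the roots by a heat flow and then use a fundamental domain adapted to each root configuration (§4).

The change of variables in §3 follows the loop-equation method of Johansson [Jo]. Heat flow on zeros goes back to Pólya and de Bruijn. The fundamental domain is that of Babai's nearest-plane algorithm, and bases adapted to a root distribution are also used in [Sm, OS].

## 2. Notation

Fix $\rho_0>1$ and put $R=\rho_0^{1/4}$. Implied constants, positive constants $c$, and the meaning of "$g$ large" depend only on $\rho_0$. For abelian varieties we take $\rho_0=\sqrt2$. Put
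$$K=\lceil(\log g)^3\rceil,\qquad M=K^5.$$

Let $\mathcal P$ be the space of real polynomials $f=y^g+c_1y^{g-1}+\dots+c_g$, with Lebesgue measure $\operatorname{vol}$. Let $V\subset\mathcal P$ consist of those with all roots in $[-2,2]$. In terms of the roots $y_1\le\dots\le y_g$, the measure on $V$ is $\prod_{i<j}|y_i-y_j|\,dy$. By Selberg's integral, $\operatorname{vol}V=v_g$ [DH, Proposition 2.2.1].

Define the polynomials $T_k$ by $T_k(2\cos\theta)=2\cos k\theta$, and put $t_k(f)=\sum_iT_k(y_i)$. Thus $t_0=2g$, and
$$z^gf(z+1/z)=\exp\Big(-\sum_{k\ge1}t_kz^k/k\Big).\tag{1}$$
For $1\le k\le g$, it follows that $t_k+kc_k$ is a polynomial in $c_1,\dots,c_{k-1}$. Write
$$\|f\|=\max_{1\le k\le2K}|t_k(f)|,\qquad V(B)=\{f\in V:\|f\|\le B\}.$$
On $[-2,2]$ we have $|T_k|\le2$ and $|T_k'|\le k^2$. So moving each root by at most $x$ within $[-2,2]$ changes $t_1,\dots,t_{2K}$ by at most $4K^2gx$.

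For $u\in\mathbf R^K$, let $|u|$ be the sup norm. The *slice*
$$\mathcal P_u=\{f:(t_1,\dots,t_K)=u\}$$
is obtained by fixing $c_1,\dots,c_K$. Give it the measure $\operatorname{vol}_u=dc_{K+1}\cdots dc_g$. Then
$$\int\operatorname{vol}_u(E)\,du=K!\operatorname{vol}(E).\tag{2}$$

Finally, put $\gamma(u)=\prod_{k\le K}\gamma_k(u_k)$ and $G(u)=K!\,v_g\,\gamma(u)$. For $|u|\le2M$,
$$G(u)\ge e^{-2g\log g},\qquad G(u')=(1+O(\varepsilon))G(u)\ \text{ if }|u'-u|\le1/g.\tag{3}$$

## 3. The volume of a slice

**Lemma 1.** $\operatorname{vol}\{f\in V:\|f\|\ge M-1\}\le e^{-K^2/100}\,v_g$.

*Proof.* We use the recursion underlying [CH, §3]:
$$\Phi_0=1,\qquad\Phi_{n+1}=z\Phi_n-\alpha_n\Phi_n^*,\qquad\Phi_n^*(z)=z^n\Phi_n(1/z).$$
Put $\alpha_{-1}=\alpha_{2g-1}=-1$. Let $\alpha_0,\dots,\alpha_{2g-2}$ be independent, with densities on $(-1,1)$ proportional to
$$(1-x^2)^{(2g-n-2)/4}\quad(n\text{ even}),\qquad(1-x)^{(2g-n+1)/4}(1+x)^{(2g-n-5)/4}\quad(n\text{ odd}).$$
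Killip and Nenciu proved that then $\Phi_{2g}^*(z)=z^gf(z+1/z)$ with $f$ uniformly distributed on $V$. This is [KN, Theorem 2] with $\beta=1$ and $a=b=0$, combined with Szegő's relation recalled in [KN, §2].

These beta distributions satisfy $\mathbf E\alpha_n^2\ll1/(2g-n)$. Put $Z=\sum_{n=-1}^{2g-1}\alpha_n^2$. Since $e^x\le1+2x$ on $[0,1]$, we get $\mathbf Ee^Z\le g^{O(1)}$.

Let $|z|=x<1$ and $\chi_n=\Phi_n/\Phi_n^*$. Then
$$\Phi_{n+1}^*=\Phi_n^*(1-\alpha_nz\chi_n),\qquad\chi_{n+1}=\frac{z\chi_n-\alpha_n}{1-\alpha_nz\chi_n}.$$
Hence $|\chi_n|\le1$ and $|\chi_{n+1}|\le x|\chi_n|+|\alpha_n|$. It follows that $|\chi_n|\le\sum_{i=1}^{n+1}x^{i-1}|\alpha_{n-i}|$. By Cauchy–Schwarz,
$$|\log\Phi_{2g}^*(z)|\le\frac1{1-x}\sum_{n=0}^{2g-1}|\alpha_n\chi_n|\le\frac Z{(1-x)^2}.$$
Cauchy's estimate in (1), with $x=1-1/(2k)$, gives $|t_k|\le8k^3Z$. So $\|f\|\ge M-1$ forces $Z\ge K^2/65$. Markov's inequality for $e^Z$ finishes the proof. ∎

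Put $D_B(u)=\operatorname{vol}_u(V(B))/\gamma(u)$.

**Lemma 2.** If $1\le B\le4K^8$ and $|u|,|u'|\le B$, then $D_B(u)\le(1+O(\varepsilon))D_{K^3B}(u')$.

*Proof.* Let $V^\circ$ be the open set of polynomials with distinct roots in $(-2,2)$. For fixed $c_1,\dots,c_{g-1}$, only finitely many $c_g$ give a point of $V\setminus V^\circ$. So this set is null in every slice. We construct a flow in $V^\circ$ that carries one slice into the other.

Put $\varphi_k=T_{k+1}-T_{k-1}$, so that $\varphi_k(2\cos\theta)=-4\sin\theta\sin k\theta$. Then $\varphi_k(\pm2)=0$, and
$$\varphi_kT_j'=j(T_{j+k}-T_{|j-k|}),$$
$$\frac{\varphi_k(y)-\varphi_k(y')}{y-y'}=T_k(y)+T_k(y')+\sum_{j=1}^{k-1}T_j(y)T_{k-j}(y').\tag{4}$$
For (4), note that $\mathcal T(y)=1+\sum_{k\ge1}T_k(y)z^k=(1-z^2)/(1-yz+z^2)$ satisfies
$$(y-y')\mathcal T(y)\mathcal T(y')=(z^{-1}-z)(\mathcal T(y)-\mathcal T(y')).$$

For $1\le k\le K$, define the vector field
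$$X_k=-\frac1{2gk}\sum_i\varphi_k(y_i)\frac\partial{\partial y_i}.$$
For every $j\ge1$,
$$X_kt_j=\frac j{2gk}(t_{|j-k|}-t_{j+k}),\qquad|X_kt_j|\le2j.\tag{5}$$
By (4), the divergence of $X_k$ with respect to $\operatorname{vol}$ satisfies
$$\begin{aligned}-2gk\operatorname{div}X_k&=\sum_i\varphi_k'(y_i)+\sum_{i<l}\frac{\varphi_k(y_i)-\varphi_k(y_l)}{y_i-y_l}\\&=\Big(g+\frac{k+1}2\Big)t_k+\frac12\sum_{j=1}^{k-1}\big(t_jt_{k-j}+t_{|k-2j|}\big).\end{aligned}$$
The last sum contains $t_0=2g$ exactly when $k$ is even. So on the open set $\Omega=\{f\in V^\circ:\|f\|<K^3B\}$,
$$\operatorname{div}X_k=-\frac{t_k+\eta_k}{2k}+O(\varepsilon).\tag{6}$$

By (5), the matrix $J=(X_kt_j)_{j,k\le K}$ is $\mathrm{Id}+O(\varepsilon)$ on $\Omega$. Applying (5) again, the derivatives of its entries along each $X_l$ are $O(K^2/g)$. Hence $\zeta=J^{-1}(u'-u)$ satisfies
$$\zeta_k=u_k'-u_k+O(\varepsilon),\qquad X_l\zeta_k=O(\varepsilon).$$
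Let $Y=\sum_k\zeta_kX_k$. On $\Omega$ we have $Yt_j=u_j'-u_j$ exactly for $j\le K$, and $|Yt_j|\le12K^2B$ for $j\le2K$. By (6),
$$\operatorname{div}Y=Y\log\gamma(t_1,\dots,t_K)+O(\varepsilon).\tag{7}$$

Follow $Y$ for unit time from a point of $V^\circ\cap V(B)\cap\mathcal P_u$. Along the trajectory, $\|f\|\le B+12K^2B<K^3B$. All the roots solve one scalar differential equation with bounded Lipschitz constant, and $\pm2$ are constant solutions. So the roots cannot collide or reach $\pm2$. The trajectory therefore stays in $\Omega$ and ends in $\mathcal P_{u'}$.

By (7) and Liouville's formula, the time-one map has Jacobian $(1+O(\varepsilon))\gamma(u')/\gamma(u)$ at the starting point. In the coordinates $(t_1,\dots,t_K,c_{K+1},\dots,c_g)$ it translates the first $K$ coordinates. Its restriction to the slice thus has the same Jacobian. It is injective, and the lemma follows. ∎

**Proposition 3.** If $|u|\le2M$ and $2K^8\le B\le4K^8$, then $\operatorname{vol}_u(V(B))=(1+O(\varepsilon))G(u)$.

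*Proof.* For $|u'|\le2M$, Lemma 2 gives
$$(1-O(\varepsilon))D_{2M}(u')\le D_B(u)\le(1+O(\varepsilon))D_{K^3B}(u').$$
Multiply by $\gamma(u')$ and integrate over $|u'|\le2M$, a set of Gaussian measure $1-O(1/g)$. By (2) and Lemma 1, we get $D_B(u)=(1+O(\varepsilon))K!\,v_g$. ∎

## 4. From volume to lattice points

Let $A$ be either $\mathcal P$ or a slice, with its Lebesgue measure $\operatorname{vol}_A$. The *free indices* are $1\le k\le g$ in the first case and $K<k\le g$ in the second. A *grid* in $A$ is a set
$$\Lambda=f_0+\sum_{k\text{ free}}\mathbf Ze_k,$$
where $f_0\in A$ and $e_k$ is a real polynomial of degree $g-k$ with leading coefficient $\delta_k>0$. We call the $\delta_k$ the *steps*.

Let $\mu_\Lambda$ be counting measure on $\Lambda$ multiplied by $\prod\delta_k$. Call $\Lambda$ *fine* if $\delta_k\le g^{-13}R^{-k}$ for every free $k$.

### Separating the roots

Let $V^*$ consist of the $f\in V$ whose roots are at distance at least $g^{-6}$ from each other and from $\pm2$. Define
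$$(\Psi f)(y)=r^{-g}\big(e^{-\tau_0\partial^2/2}f\big)(ry),\qquad\tau_0=g^{-10},\quad r=1+g^{-3}.$$
This map is linear and triangular on coefficients, with diagonal entries $r^{-k}$. It therefore permutes the slices and takes fine grids to fine grids. It preserves the corresponding measures $\operatorname{vol}_A$ and $\mu_\Lambda$ up to a factor $1+O(1/g)$.

**Lemma 4.** If $f\in V$, then $\Psi f\in V^*$ and $|t_k(\Psi f)-t_k(f)|\le1/g$ for $k\le2K$.

*Proof.* By continuity we may assume that $f$ has distinct roots. While they remain distinct, the roots of $e^{-\tau\partial^2/2}f$ are real and satisfy $\dot y_i=\sum_{j\ne i}(y_i-y_j)^{-1}$. Put $U=\sum_i\dot y_i^2$. Then
$$U=\sum_{i<j}\frac{\dot y_i-\dot y_j}{y_i-y_j}=2\sum_{i<j}\frac1{(y_i-y_j)^2},$$
because the terms with three distinct indices cancel. By Cauchy–Schwarz,
$$\dot U=-2\sum_{i<j}\Big(\frac{\dot y_i-\dot y_j}{y_i-y_j}\Big)^2\le-\frac{4U^2}{g^2}.$$
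So $U$ decreases, the roots never collide, and $U(\tau)\le g^2/(4\tau)$.

At time $\tau_0$ the gaps are therefore at least $2g^{-6}$, and each root has moved by at most $\int_0^{\tau_0}\sqrt U\le g^{-4}$. After division by $r$, the roots lie in $[-2+g^{-3},2-g^{-3}]$ and have gaps at least $g^{-6}$. They have moved by $O(g^{-3})$ in total, so each $t_k$ with $k\le2K$ changes by $O(K^2g^{-2})$. ∎

### The comparison lemma

Put $\sigma=g^{-10}$ and $\omega=g^{-2}$. For $E\subset V^*$, let $E^+\subset V$ be the set of polynomials obtained from members of $E$ by moving each root by at most $3\sigma$ along the real line.

**Lemma 5.** Let $\Lambda$ be a fine grid in $A$, and let $(\mu,\mu')$ be $(\mu_\Lambda,\operatorname{vol}_A)$ or $(\operatorname{vol}_A,\mu_\Lambda)$. For compact $E\subset V^*\cap A$,
$$\mu(E)\le(1+O(1/g))\,\mu'(E^+)+e^{-cg^2/\log g}.$$

*Proof.* We regard $\mu$ and $\mu'$ as measures on $\mathcal P$ supported on $A$.

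*Step 1: linearization.* Let $s_1<\dots<s_g$ be points of $[-2,2]$ with gaps at least $g^{-6}/2$, and put $f_s=\prod(y-s_j)$. Each $f\in\mathcal P$ can be written uniquely as
$$f=f_s\cdot\Big(1+\sum_j\frac{\lambda_j}{y-s_j}\Big),\qquad\lambda_j=\frac{f(s_j)}{f_s'(s_j)}.$$
Let $\Pi_s(x)$ be the parallelepiped on which all $|\lambda_j|\le x$. Let $Q_s(x)$ be the set of real-rooted $f$ with $|y_j-s_j|\le x$ for all $j$. For $0<x\le2\sigma$,
$$Q_s(x)\subset\Pi_s((1+\omega)x),\qquad\Pi_s(x)\subset Q_s((1+\omega)x).\tag{8}$$
The first inclusion holds because
$$\lambda_j=(s_j-y_j)\prod_{i\ne j}\frac{s_j-y_i}{s_j-s_i}=(s_j-y_j)(1+O(g^{-3})).$$
For the second, take $y=s_j\pm(1+\omega)x$. There
$$(y-s_j)f(y)/f_s(y)=(y-s_j)(1+O(g^{-3}))+\lambda_j$$
has the sign of $y-s_j$. So $f$ has a root between these two points, for each $j$.

*Step 2: an adapted basis.* Let $P_0,\dots,P_{g-1}$ be the monic orthogonal polynomials for counting measure on $\{s_j\}$. Let $n_0,\dots,n_{g-1}$ be their $\ell^2$ norms. For $1\le k\le g$, put
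$$\tilde e_k(y)=\frac{f_s(y)}{n_{k-1}^2}\sum_j\frac{P_{k-1}(s_j)}{y-s_j}.$$
Expanding at infinity and using orthogonality shows that $\tilde e_k$ is monic of degree $g-k$. Adding $\tilde e_k$ to $f$ changes each $\lambda_j$ by at most $1/n_{k-1}$. Moreover,
$$f=f_s+\sum_k\xi_k\tilde e_k,\qquad\xi_k=\sum_j\lambda_jP_{k-1}(s_j).\tag{9}$$
Call $s$ *good* if $n_k\ge R^{-k/2}$ for all $0\le k<g$, and *bad* otherwise.

*Step 3: good $s$.* By triangularity,
$$\mathcal F=\Big\{\sum_{k\text{ free}}x_k\tilde e_k:0\le x_k<\delta_k\Big\}$$
has volume $\prod\delta_k$, and its translates by the points of $\Lambda$ tile $A$. Adding an element of $\pm\mathcal F$ changes each $\lambda_j$ by at most
$$\sum_k\delta_k/n_{k-1}\le g^{-13}\sum_kR^{-k/2}\le\omega\sigma.$$
Hence $\mu(\Pi_s(x))\le\mu'(\Pi_s(x+\omega\sigma))$ for either order of the two measures. With (8) this gives
$$\mu(Q_s(\sigma))\le\mu'(Q_s(\sigma')),\qquad\sigma'=(1+4\omega)\sigma.\tag{10}$$

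*Step 4: bad $s$.* The polynomial $P_k$ has the least norm among monic polynomials of degree $k$. Thus $n_{i+j}\le n_in_j$ for $i+j<g$. Also $n_0=\sqrt g$, and $n_k\le2\sqrt g$ by comparison with $T_k$.

Suppose $n_k<R^{-k/2}$, so that $k\ge1$. Write $g-1=mk+l$ with $0\le l<k$. Then $mk\ge g/2$, so
$$n_{g-1}\le n_k^mn_l\le2\sqrt g\,R^{-g/4}.\tag{11}$$

We next show that $n_j/n_{j-1}\ge g^{-7}$ for $1\le j<g$. Put $p_i=P_i/n_i$ and $\mathbf p=(p_0,\dots,p_{j-1})^T$. The three-term recurrence gives a real symmetric $j\times j$ matrix $J_j$ with
$$(y-J_j)\mathbf p(y)=\frac{n_j}{n_{j-1}}\,p_j(y)\,(0,\dots,0,1)^T.$$
Since $j<g$, some $s_i$ is at distance at least $g^{-6}/4$ from every eigenvalue of $J_j$. At this point $\mathbf p$ has Euclidean norm at least $p_0=g^{-1/2}$, and $|p_j|\le1$. This proves the claim.

Together with (11), the claim shows that $n_{k-1}\le R^{-g/8}$ for all $k\ge g-cg/\log g$.

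On $\Pi_s(2\sigma)$, formula (9) gives $|\xi_k|\le2\sigma\sqrt g\,n_{k-1}$. So once $c_1,\dots,c_{k-1}$ are fixed, $c_k$ lies in an interval of length $4\sigma\sqrt g\,n_{k-1}$. On $\Lambda$ it also lies in a progression of difference $\delta_k$. For either measure, therefore,
$$\mu(Q_s(\sigma))\le\prod_{k\text{ free}}\big(\delta_k+4\sigma\sqrt g\,n_{k-1}\big)\le e^{-cg^2/\log g}.\tag{12}$$
Indeed, every factor is at most 1, and $\gg g/\log g$ of them are at most $2R^{-g/8}$.

*Step 5: averaging.* Let $\Sigma$ be the set of $s$ within sup-distance $\sigma$ of the root vector of a member of $E$. Steps 1–4 apply to each $s\in\Sigma$, and $Q_s(\sigma')\subset E^+$. By Fubini's theorem, (10) and (12),
$$(2\sigma)^g\mu(E)\le\int_\Sigma\mu(Q_s(\sigma))\,ds\le(2\sigma')^g\mu'(E^+)+4^ge^{-cg^2/\log g}.$$
Now $(\sigma'/\sigma)^g=1+O(1/g)$ and $\sigma^{-g}=e^{O(g\log g)}$. The lemma follows after decreasing $c$. ∎

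**Proposition 6.**

(a) If $|u|\le M$ and $\Lambda$ is a fine grid in $\mathcal P_u$, then $\mu_\Lambda(V(3K^8))=(1+O(\varepsilon))G(u)$.

(b) If $\Lambda$ is a grid in $\mathcal P$ with steps $\delta_k\le\rho_0^{-k}$, then $\mu_\Lambda\{f\in V:\|f\|\ge M\}\le v_g/g$.

*Proof.* (a) Define the continuous map $\psi$ by $\Psi\mathcal P_x=\mathcal P_{\psi(x)}$. For $|x|\le2M$, the slice $\mathcal P_x$ meets $V$ by Proposition 3. Lemma 4 then gives $|\psi(x)-x|\le1/g$. By (3), the additive error in Lemma 5 is negligible compared with $G(u)$.

For the upper bound, apply Lemma 5 to the grid $\Psi\Lambda$ and the set $E=\Psi(\Lambda\cap V(3K^8))$. We have $E^+\subset V(4K^8)$. Proposition 3 at $\psi(u)$, with (3), gives the bound.

For the lower bound, note that $x\mapsto u+x-\psi(x)$ maps the cube $|x-u|\le1/g$ to itself. By Brouwer's theorem, $\psi(x)=u$ for some $x$ in this cube. Put $E=\Psi(\mathcal P_x\cap V(2K^8))$. By Proposition 3 and (3), $\operatorname{vol}_u(E)=(1+O(\varepsilon))G(u)$. Since $E^+\subset V(3K^8)$, Lemma 5 with $\mu=\operatorname{vol}_u$ gives the bound.

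(b) Replace $e_k$ by $g^{-13}e_k$ for $k\le K$. This gives a fine grid $\Lambda'\supset\Lambda$ with $\mu_\Lambda\le g^{13K}\mu_{\Lambda'}$. Apply $\Psi$, then Lemma 5, then Lemma 1. The measure in question is at most
$$2g^{13K}\big(v_ge^{-K^2/100}+e^{-cg^2/\log g}\big)\le v_g/g.\qquad∎$$

## 5. Integer polynomials with roots in an interval

Let $I=[y_0-2\rho,y_0+2\rho]$ with $\rho\ge\rho_0$. Let $\mathcal H$ be the set of $h=y^g+b_1y^{g-1}+\dots+b_g\in\mathbf Z[y]$ with all roots in $I$. Put
$$f_h(y)=\rho^{-g}h(y_0+\rho y),\qquad\mathcal V=v_g\,\rho^{g(g+1)/2}.$$
As $h$ runs over all monic integer polynomials of degree $g$, the $f_h$ form a grid with steps $\rho^{-k}$. Also, $t_k(f_h)+k\rho^{-k}b_k$ depends only on $b_1,\dots,b_{k-1}$. For $n\le g$, define
$$w_n(b)=\prod_{k\le n}k\rho^{-k}\gamma_k(t_k(f_h)),\qquad\Theta^{(n)}=\sum_{b\in\mathbf Z^n}w_n(b),\qquad\Theta(I,g)=\Theta^{(g)}.$$

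Call $(b_1,\dots,b_K)$ the *head* of $h$. It determines the slice $\mathcal P_u$ containing $f_h$. Call the head *central* if $|u|\le M$. Call $h\in\mathcal H$ *typical* if its head is central and $\|f_h\|\le3K^8$.

**Proposition 7.**

(a) At most $\mathcal V/g$ members of $\mathcal H$ are not typical.

(b) Fix a central head $b$, an integer $1\le m\le\rho^{K/2}$, and a residue class of $(b_{K+1},\dots,b_g)$ modulo $m$. The number of typical $h$ with these data is
$$(1+O(\varepsilon))\,m^{-(g-K)}\,w_K(b)\,\mathcal V.$$

(c) $\Theta(I,g)\asymp1$, and $\sum_{b\text{ central}}w_K(b)=(1+O(1/g))\Theta(I,g)$.

*Proof.* Part (a) follows from Proposition 6(b). In (b), the head and the congruences define a grid in a slice with steps $m\rho^{-k}\le R^{-2k}$ for $k>K$. This grid is fine, so Proposition 6(a) applies.

For (c), fix $b_1,\dots,b_{k-1}$. Poisson summation gives
$$\sum_{b_k\in\mathbf Z}k\rho^{-k}\gamma_k(t_k)=1+2\sum_{j\ge1}e^{-4\pi^2j^2\rho^{2k}/k}\cos\frac{2\pi j\rho^k(t_k+\eta_k)}k,\tag{13}$$
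where the cosine does not depend on $b_k$. This sum is $1+O(\exp(-\rho_0^{2k}/k))$. It is also bounded below by a positive constant depending only on $k$, being a Riemann sum for $\gamma_k$ of mesh at most $k$.

Summing over the variables from last to first, we get $\Theta^{(n)}\asymp1$ and $\Theta^{(g)}=(1+O(1/g))\Theta^{(K)}$. For $k\le K$, the terms of (13) with $|t_k|>M$ contribute at most $\int_{|t|>M-K}\gamma_k\le e^{-K}$. So the non-central heads have total weight $O(Ke^{-K})$. ∎

Taking $m=1$ proves the counting formula in Theorem C.

### The Weil interval

Take $I=[-2\sqrt q,2\sqrt q]$ and write $F_h=x^{2g}+a_1x^{2g-1}+\cdots$. For $n\le g$, the map $(b_1,\dots,b_n)\mapsto(a_1,\dots,a_n)$ is a bijection of $\mathbf Z^n$, and $t_k(f_h)=q^{-k/2}S_k$. So the weights $w_n$ are those of §1, and $\Theta^{(n)}$ does not depend on $g$. By (13), the limit $\Theta_q$ exists and $\Theta(I,g)=\Theta_q+O(1/g)$.

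To estimate it, put $x=e^{-\pi^2q}<10^{-8}$. By (13),
$$\Theta^{(1)}=1+2\sum_{j\ge1}x^{4j^2}.$$
Since $S_2=a_1^2-2a_2$, the sum (13) for $k=2$ is $1+2\sum_{j\ge1}(-1)^{j(a_1+q)}x^{2qj^2}$. Poisson summation also gives
$$\sum_{a_1}(-1)^{a_1}w_1(a_1)=2\sum_{j\ge0}x^{(2j+1)^2}.$$
Hence $|\Theta^{(2)}-\Theta^{(1)}|\le5x^5$.

For $k\ge3$, the sum (13) differs from 1 by at most $3x^{2^{k+1}/k}$. These factors change the total by at most $x^5$. Thus $|\Theta_q-1-2x^4|\le7x^5$, as stated in Theorem A.

## 6. Galois groups

We combine van der Waerden's method of reduction modulo primes with Turán's second-moment argument. Let $\mathcal L$ be a set of $g^2$ primes in $[7,g^3]$. In the Weil case, choose it to avoid $p$.

**Lemma 8.** Fix a central head. For each $\ell\in\mathcal L$, let $\mathcal E_\ell$ be a set comprising a proportion $\gg1/g$ of the monic degree-$g$ polynomials over $\mathbf F_\ell$ with that head. Then all but a proportion $O(\varepsilon)$ of the typical $h$ with that head reduce into some $\mathcal E_\ell$.

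*Proof.* Let $Z(h)$ count the $\ell$ with $h\bmod\ell\in\mathcal E_\ell$. Let $z\gg g$ be the sum of the proportions. Proposition 7(b), with moduli $\ell$ and $\ell\ell'\le g^6$, gives
$$\mathbf EZ=(1+O(\varepsilon))z,\qquad\mathbf EZ^2\le(1+O(\varepsilon))(z+z^2).$$
By Chebyshev's inequality, $Z=0$ has probability $O(\varepsilon)$. ∎

We use the prime polynomial theorem for Hayes classes, with the error term that follows from Weil's theorem [Ha, Rh]. Let $Q\in\mathbf F_\ell[y]$ be monic of degree at most 2, and let $n>K$. The number of monic irreducibles of degree $n$ with a prescribed head and a prescribed invertible residue modulo $Q$ is
$$\frac{\ell^{\,n-K}}{n\,\#(\mathbf F_\ell[y]/Q)^\times}+O(K\ell^{n/2}).\tag{14}$$
With $Q=1$ and $n=g$, Lemma 8 shows that all but a proportion $O(\varepsilon)$ of $\mathcal H$ is irreducible. This completes the proof of Theorem C.

**Proposition 9.** For the Weil interval, $F_h$ has distinct roots and Galois group $W_g$ for all but a proportion $O(\varepsilon)$ of $h\in\mathcal H$.

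*Proof.* Take $Q=y^2-4q$. Call a monic irreducible $P\nmid Q$ over $\mathbf F_\ell$ *split* if $Q$ is a square modulo $P$, and *inert* otherwise. If $P$ is split, then $F_P$ is a product of two distinct irreducibles of degree $\deg P$. If $P$ is inert, then $F_P$ is irreducible.

The polynomial $P$ is split exactly when $\operatorname{Res}(P,Q)$ is a square. This resultant is the norm of $P$ from $\mathbf F_\ell[y]/Q$ to $\mathbf F_\ell$. So the condition selects half of the invertible classes modulo $Q$.

Consider reductions $h\equiv P_*P$, with $P$ split irreducible and $P_*$ monic of one of the following four types.

| Type | $P_*$ for $g$ even | $P_*$ for $g$ odd |
|---|---|---|
| 1 | $1$ | $1$ |
| 2 | linear | linear |
| 3 | irreducible quadratic times linear | irreducible quadratic |
| 4 | inert linear | inert linear times split linear |

Each type allows $\gg\ell^{\deg P_*}$ choices of $P_*$. Given $P_*$, prescribing the head of $h$ amounts to prescribing the head of $P$. By (14), each type has proportion $\gg1/g$. By Lemma 8 and Proposition 7, all four types occur for all but a proportion $O(\varepsilon)$ of $h$.

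For such $h$, types 1 and 2 show that the Galois group of $h$ is doubly transitive. In type 3 the degree of $P$ is odd, so a power of Frobenius is a transposition. The Galois group of $h$ is therefore $\mathfrak S_g$.

In type 4, the reduction of $F_h$ is squarefree, with one quadratic factor and all other factors of odd degree. A power of Frobenius then exchanges a single pair of roots $\{\varpi,q/\varpi\}$ and fixes the rest. A subgroup of $W_g$ that contains such an element and surjects onto $\mathfrak S_g$ is all of $W_g$. ∎

## 7. The Honda–Tate condition and the proof of Theorem A

By the Honda–Tate theorem [Ta], simple isogeny classes correspond to conjugacy classes of Weil $q$-numbers $\varpi$. The Frobenius polynomial is $m_\varpi^e$, where $m_\varpi$ is the minimal polynomial. The exponent $e$ is the least common denominator of the numbers $\operatorname{ord}_p\phi(0)/\nu$, for the $\mathbf Q_p$-irreducible factors $\phi$ of $m_\varpi$, together with $1/2$ if $\varpi$ is real.

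The $F_h$ with $h\in\mathcal H$ are exactly the monic integer polynomials of degree $2g$ whose roots have modulus $\sqrt q$ and whose real roots have even multiplicity. Hence $N_q(g)$ is the number of admissible $h\in\mathcal H$.

By Hensel's lemma, $h=HU$ uniquely over $\mathbf Z_p$, with $H$ monic, $H\equiv y^d\bmod p$, and $U(0)$ a unit. The roots of $F_U$ have valuation $0$ or $\nu$. Those of $F_H$ have valuation strictly between $0$ and $\nu$. Thus $h$ is admissible exactly when $H$ is, and the $p$-rank is then $g-d$.

Fix a central head, and put $d_0=\lceil\log_2g\rceil$ and $L=\lfloor\nu K/4\rfloor$. First consider the model in which the remaining coefficients of $h$ are independent and Haar-distributed in $\mathbf Z_p$.

**The law of $H$.** Let $H_0\equiv y^d\bmod p$ be monic of degree $d\le d_0$. By uniqueness of Hensel factorization, $H\equiv H_0\bmod p^n$ exactly when the remainder of $h$ on division by $yH_0$ is a unit multiple of $H_0$ modulo $p^n$. This remainder is Haar-distributed, so the probability is $(1-1/p)p^{-nd}$.

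Consequently, $h$ is admissible with $\deg H=d$ with probability $\kappa_{q,d}$. Also, $\deg H>d_0$ has probability $p^{-d_0-1}\le1/g$, and $\sum_{d>d_0}\kappa_{q,d}\le1/g$.

**Reduction to a congruence condition.** Call $h$ *regular* if $d\le d_0$ and $\operatorname{ord}_p\operatorname{disc}F_H\le L/3$. The case $d=0$ counts as regular. Both $d$ and regularity depend only on $h\bmod p^L$.

For regular $h$, admissibility also depends only on $h\bmod p^L$. Indeed, suppose $\tilde H\equiv H\bmod p^L$. By Hensel's lemma, each root $\varpi$ of $F_H$ has a unique root $\tilde\varpi$ of $F_{\tilde H}$ with
$$\operatorname{ord}_p(\tilde\varpi-\varpi)\ge2L/3>\nu.$$
Differences of distinct roots of $F_H$ have valuation at most $L/6$. So $\varpi\mapsto\tilde\varpi$ is a Galois-equivariant bijection that preserves valuations, and it preserves admissibility.

Irregular $h$ are rare. For $1\le d\le d_0$,
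$$\operatorname{disc}F_H=q^{d(d-1)}(\operatorname{disc}H)^2H(2\sqrt q)H(-2\sqrt q).$$
As a polynomial in $H(0)$, with the other coefficients fixed, this has degree $2d$ and leading coefficient $q^{d(d-1)}d^{2d}$. That coefficient has valuation $O(\nu d_0^2)$, which is at most $L/12$.

So irregularity forces $H(0)$ to lie within $p^{-L/(8d)}$ of one of $2d$ points of $\overline{\mathbf Q}_p$. The probability of irregularity is therefore at most
$$\frac1g+\sum_{d=1}^{d_0}2d\,p^{-L/(8d)}=O(1/g).$$

**Conclusion.** Since $p^L\le q^{K/4}=\rho^{K/2}$, Proposition 7(b) transfers these probabilities to the typical $h$. For each central head $b$,
$$\#\{h\text{ typical and admissible with head }b\}=(\kappa_q+O(\varepsilon))\,w_K(b)\,\mathcal V.\tag{15}$$
The same holds with $\kappa_{q,d}$ in place of $\kappa_q$ if we also require $p$-rank $g-d$. As $\kappa_q\ge1/2$, summing (15) and using Proposition 7(a),(c) proves the asymptotic formula.

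It remains to bound $\kappa_q$. If $\nu=1$, every $H$ is admissible, so $\kappa_{q,d}=(1-1/p)p^{-d}$ and $\kappa_q=1$.

In general, an admissible $H\equiv y^d\bmod p$ with $d\ge1$ has $\operatorname{ord}_pH(0)\ge\nu/2$. This is clear if some root of $H$ has valuation at least $\nu/2$. Otherwise $\operatorname{ord}_pH(0)$ is the sum of the valuations of those roots of $F_H$ that have valuation below $\nu/2$, and admissibility makes this a positive multiple of $\nu$. Hence
$$\sum_{d\ge1}\kappa_{q,d}\le(1-1/p)\sum_{d\ge1}p^{-(d-1)}q^{-1/2}=q^{-1/2}.\qquad∎$$

## 8. Proof of Theorem B

**Parts 3 and 4.** Sum (15), or its version with fixed $p$-rank, over the relevant heads. Then divide by $N_q(g)$.

**Part 1.** We have
$$\frac{v_g}{v_{g-1}}=\frac2g\cdot\frac{4^g}{\binom{2g}g}\sim2\sqrt{\pi/g}.$$
By Theorem A, $N_q(g-1)/N_q(g)\sim\sqrt g\,q^{-g/2}/(2\sqrt\pi)$. For $2\le i\le g/2$, Theorem A also gives
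$$\frac{N_q(i)N_q(g-i)}{N_q(g)}\ll_q\big(C\sqrt g\,q^{-(g-i)/2}\big)^i,$$
and the sum of these bounds is $o(q^{-g/2})$. For $g\ge3$, Poincaré reducibility gives
$$N_q(1)N_q^{\rm s}(g-1)\le N_q(g)-N_q^{\rm s}(g)\le\sum_{1\le i\le g/2}N_q(i)N_q(g-i).$$
The upper bound shows that $N_q^{\rm s}(g)\sim N_q(g)$. Both bounds are then asymptotic to $N_q(1)N_q(g-1)$, which proves the claim.

**Part 2.** Since $\kappa_q\ge1/2$, Proposition 9 shows that $F$ has distinct roots and Galois group $W_g$ with probability $1-O(\varepsilon)$. Assume this. Let the roots be $\varpi_i,\bar\varpi_i$, and put $z_i=\varpi_i^2/q$.

The multiplicative relations among the $z_i$ span a $W_g$-stable subspace of the irreducible representation $\mathbf Q^g$. If this subspace were everything, each $z_i$ would be a root of unity and the Galois group would be abelian. So the $z_i$ are multiplicatively independent.

For every $n\ge1$, the $n$th powers of the $2g$ roots are therefore distinct and conjugate. The Frobenius polynomial over $\mathbf F_{q^n}$ is thus irreducible, and the class is absolutely simple.

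Howe [Ho] proved that a simple isogeny class contains a principally polarized variety in each of two cases:

- its dimension is odd;
- $\mathbf Q(\varpi)$ is a CM field ramified over its real subfield at a finite prime.

So suppose $g$ is even. The positive integer $\prod_i(\varpi_i-\bar\varpi_i)^2$ is not a square, because exchanging one pair of roots negates its square root. This integer is the norm of $(\varpi-\bar\varpi)^2$ from the real subfield. Hence $(\varpi-\bar\varpi)^2$ has odd valuation at some finite prime, and that prime ramifies in $\mathbf Q(\varpi)$. ∎
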